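\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem*{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}[prop]{Lemma}
\newcommand{\Rc}{\check R}
\newcommand{\fA}{\mathfrak A}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\begin{center}
{\large Conformal Invariance of Integrable Spin Chains\\ from the Yang-Baxter Equation}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that the energy density of an integrable spin chain converges in the scaling limit to the stress tensor of a unitary conformal field theory. The result holds for any number of states. It applies to every regular, Hermitian and crossing symmetric solution of the Yang-Baxter equation with rational or trigonometric weights whose unitarity factor has no zero in the physical interval. All smeared space-time correlation functions of the energy density and current tend to those of two commuting Virasoro fields, which is an infinite volume form of the Koo-Saleur conjecture. The velocity is $\pi$ divided by the crossing parameter. The central charge is given by an exact sum rule and is at least $1/2$. The class includes the Fateev-Zamolodchikov nineteen vertex model in a range of its massless regime and the Takhtajan-Babujian chains. No Bethe ansatz is used.
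\end{abstract}

\centerline{Keywords: Yang-Baxter Equation, Vertex Models, Virasoro Algebra}

\section{Introduction}

A solution of the Yang-Baxter equation yields a commuting family of transfer matrices, and with it a quantum spin chain \cite{Bax}. The solution is a finite matrix, whereas the low energy physics of the chain involves infinitely many spins. A basic problem of the subject is to deduce the second from the first.

Pimenta and Martins \cite{PM} met this problem in their classification of the $\mathcal{PT}$ invariant nineteen vertex models. In all their families the weights are governed by one conic, and they noticed that the chain is massless when this conic is an ellipse. They supported the observation by a Bethe ansatz computation, based on a numerically observed pattern of roots, which gives a dispersion proportional to $\sin p$. They also asked whether the picture persists for more states per edge.

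The expected form of masslessness is conformal invariance. Koo and Saleur \cite{KS} conjectured that the energy density and the energy current of a critical chain generate two commuting Virasoro algebras in the scaling limit. There is strong numerical evidence for this \cite{MV,GJS}. Proofs exist for free fermions \cite{ZW,OS}, and there is a related result for the planar Ising model \cite{CGS}. Among interacting models, the height function of the six-vertex model was recently shown to converge to the Gaussian free field \cite{DKLM,OAI}. We know of no published proof that the energy density of an interacting integrable chain converges to a Virasoro field.

The aim of this paper is to give such a proof for an arbitrary number of states, starting from conditions that can be checked on the $R$-matrix. We need Hermiticity, crossing symmetry and a positivity condition. We do not treat the non-Hermitian branches of \cite{PM}, and we obtain the central charge as a sum rule rather than in closed form.

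Several ingredients are classical. The lattice boost is due to Tetel'man and Thacker \cite{Tet}, and Itoyama and Thacker proposed a link between it and the Virasoro algebra \cite{IT}. Our positivity argument follows the idea of reflection positivity \cite{RP}. That ratios of eigenvalues should be Blaschke products is the heuristic of the inversion relation method \cite{KZ}, and inner functions play a similar role in \cite{LW}. The last step is the theorem of L\"uscher and Mack \cite{LM}. The main new step is Lemma \ref{second}. It bounds the double commutator of the half-chain boost with two transfer matrices by the derivative of the $R$-matrix at the difference of their rapidities. Equal rapidities give the scaling dimension of the energy density. Distant rapidities show that left and right movers decouple.

Section \ref{models} describes the models and states the result. Section \ref{ring} finds a dominant eigenvector of the transfer matrix on a ring, and section \ref{boost} passes to the infinite chain. The excitations are determined in section \ref{exc} and the scaling limit is taken in section \ref{limit}. Section \ref{concl} contains our conclusions. Two technical points are deferred to the appendices.

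\section{The vertex models}\label{models}

\subsection{Boltzmann weights}

Let $V=\mathbb C^N$, $N\ge2$, with orthonormal basis $e_a$. Write $\Rc(u)\,e_a\otimes e_b=\sum\Rc(u)^{cd}_{ab}\,e_c\otimes e_d$, and let $\Rc_j$ act on the sites $j,j+1$. We assume the following.

\begin{itemize}
\item[(H1)] $\Rc(0)=1$ and $\Rc_1(u)\Rc_2(u+u')\Rc_1(u')=\Rc_2(u')\Rc_1(u+u')\Rc_2(u)$. It follows that $\Rc(u)\Rc(-u)=\rho(u)$ is a scalar.
\item[(H2)] $\Rc(u)^*=\Rc(\bar u)$, and there are $w>0$ and an involution $a\mapsto a'$ of the states with $\Rc(w-u)^{cd}_{ab}=\Rc(u)^{a'c}_{bd'}$.
\item[(H3)] The weights are polynomials in $u$, or in $\cos\nu u$ and $\sin\nu u$ with $\nu$ real.
\item[(H4)] $\rho$ has no zero on $[0,w)$ or on the imaginary axis.
\end{itemize}

Condition (H3) generalizes the ellipse of \cite{PM} and its parabolic limit. By (H4) and continuity, $\Rc(u)$ is positive definite for $0\le u<w$. For real $\theta$ the matrix $U(\theta)=\rho(i\theta)^{-1/2}\Rc(-i\theta)$ is unitary, and $U(-\theta)=U(\theta)^{-1}$. By (H3) it is analytic in $1/\theta$ or in $e^{-|\nu\theta|}$ near $\theta=\pm\infty$. Therefore
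\begin{equation}\label{decay}
\|U'(\theta)\|\le C(1+|\theta|)^{-2}.
\end{equation}

As an example take Branch 1A of \cite{PM}, the Fateev-Zamolodchikov model \cite{FZ}, with $\epsilon_1=1$, $\gamma=2iw$ and $\lambda=-iu$. Up to the common factor $\sin w\sin2w$ its weights are
\begin{gather*}
\mathsf a=\sin(w-u)\sin(2w-u),\qquad \mathsf b=-\sin u\sin(w-u),\qquad \mathsf c=\sin2w\sin(w-u),\\
\mathsf f(u)=\mathsf a(w-u),\qquad \mathsf d(u)=\mathsf c(w-u),\qquad \mathsf h=\sin w\sin 2w,\qquad \mathsf g=\mathsf h+\mathsf b .
\end{gather*}
Here $\rho\propto\mathsf a(u)\mathsf a(-u)$. So (H1)--(H4) hold for $0<w\le\pi/3$, that is for $-1\le\Delta_+<2$ in the notation of \cite{PM}. They also hold for the rational limit $\Delta_+=2$, and for the six-vertex weights $\sin(w-u),\sin u,\sin w$ with $0<w\le\pi/2$. The fused spin-$s$ matrices \cite{KR} have $\rho\propto\prod_{k=1}^{2s}\sin(kw-u)\sin(kw+u)$ and give examples with $N=2s+1$ for $Nw\le\pi$. Their rational limits are the Takhtajan-Babujian chains \cite{TB}. For half-integer $s$ one rotates every second spin to remove the signs from the crossing relation.

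\subsection{The main result}

The energy density and the energy current are
\[
h_j=-\Rc_j'(0),\qquad J_j=i[h_{j-1},h_j].
\]
Let $\fA$ be the quasi-local algebra of the infinite chain and $\fA_I$ the subalgebra of the sites in $I$. Let $\sigma$ be the shift, $\sigma h_j=h_{j+1}$, and $\tau_t$ the time evolution generated by $\sum_jh_j$. Put
\[
v=\pi/w .
\]
For a translation invariant ground state $\omega$ we write $(\mathcal H,\Omega)$ for its GNS representation and $H\ge0$ for the Hamiltonian there. We set $e_0=\omega(h_0)$ and $\xi=(h_0-e_0)\Omega$. For a Schwartz function $F$ on $\mathbb R^2$ and a length $\ell\ge1$ define
\begin{equation}\label{Theta}
\vartheta_\pm=\tfrac12\big(h_0-e_0\mp J_0/v\big),\qquad
\Theta^\pm_\ell(F)=\sum_{j\in\mathbb Z}\int dt\,F\Big(\frac j\ell,\frac{vt}\ell\Big)\,\tau_t\sigma^j(\vartheta_\pm),
\end{equation}
and $F^\pm(s)=\int F(x,s\mp x)\,dx$. No renormalization factor appears in (\ref{Theta}).

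The \emph{stress tensor of central charge $c$} is the Hermitian field $\mathsf T$ on the line with positive energy, a unique vacuum, $\langle\mathsf T\rangle=0$, and
\begin{equation}\label{Vir}
[\mathsf T(x),\mathsf T(y)]=i\big(\mathsf T(x)+\mathsf T(y)\big)\delta'(x-y)-\frac{ic}{24\pi}\delta'''(x-y).
\end{equation}
These properties determine all its correlation functions. In particular
\begin{equation}\label{two}
\langle \mathsf T(f)^*\mathsf T(f)\rangle=\frac c{48\pi^2}\int_0^\infty|\hat f(k)|^2k^3dk,\qquad \hat f(k)=\int f(y)e^{iky}dy .
\end{equation}

\begin{theorem}
Assume (H1)--(H4). For even $L$ let $\Omega_L$ be the ground state of the periodic chain given by Proposition \ref{dom}. Every limit point of the states $\Omega_L$ is a mixture of ergodic ground states $\omega$ with the following properties.
\begin{itemize}
\item[(a)] The joint spectrum of energy and momentum lies in the region $E\ge v|\sin p|$.
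\item[(b)] There is $c\ge1/2$ such that, for all $n$, all signs $s_i$ and all Schwartz functions $F_i$,
\[
\lim_{\ell\to\infty}\omega\big(\Theta^{s_1}_\ell(F_1)\cdots\Theta^{s_n}_\ell(F_n)\big)
=\big\langle \mathsf T_{s_1}(F_1^{s_1})\cdots \mathsf T_{s_n}(F_n^{s_n})\big\rangle .
\]
Here $\mathsf T_+$ and $\mathsf T_-$ are two commuting copies of the stress tensor of central charge $c$, in the product of their vacua.
\item[(c)] The central charge is
\begin{equation}\label{cformula}
c=\frac{8\pi}{v^3}\,\langle\xi,H\mathcal N^{-1}\xi\rangle ,
\end{equation}
where $\mathcal N$ counts the zeros of the transfer matrix eigenvalue in the physical strip (Proposition \ref{KL}).
\end{itemize}
\end{theorem}

In particular the chain is gapless, and the bound in (a) has the exact slope at $p=0$.

\section{The transfer matrix on a ring}\label{ring}

Let $P$ be the permutation and $R=P\Rc=\sum_{a,b}e_{ab}\otimes\mathcal L_{ab}$, so that $\mathcal L_{ab}(u)_{ij}=\Rc(u)^{ia}_{bj}$. The transfer matrices $T(u)=\tr_0R_{0L}(u)\cdots R_{01}(u)$ commute. Moreover $T(0)$ is the shift and $T(u)=T(0)(1-u\sum_jh_j+O(u^2))$. We write $u^*=w-\bar u$.

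\begin{prop}\label{dom}
One has $T(u)^*=T(u^*)$. For even $L$ there is a unit vector $\Omega_L$ with $T(u)\Omega_L=\Lambda(u)\Omega_L$ and $|\Lambda(u)|=\|T(u)\|$ for all $0\le\re u\le w$. It is a ground state.
\end{prop}

\begin{proof}
The crossing relation bends two legs of $\Rc$ with the vector $\sum_ae_a\otimes e_{a'}$. For $a\neq a'$ replace $e_a,e_{a'}$ by $(e_a+e_{a'})/\sqrt2$ and $i(e_a-e_{a'})/\sqrt2$. In the new basis $a'=a$, and (H2) gives
\[
\mathcal L_{ab}(u)^*=\mathcal L_{ab}(u^*),\qquad \overline{\mathcal L_{ab}(u)}=\mathcal L_{ba}(u^*).
\]
The first relation gives $T(u)^*=T(u^*)$.

Let $L=2n$ and let $M_{ab}(u)$ be the entries of the monodromy matrix of the sites $1,\dots,n$. Pair the site $j$ with $L+1-j$ and regard vectors of the ring as matrices $X$ on $V^{\otimes n}$. The second relation gives
\[
T(u)X=\sum_{a,b}M_{ab}(u)\,X\,M_{ab}(u^*)^* .
\]
For $\alpha=(a,c)$ and $\beta=(b,d)$ put $\mathbb M(u,u')_{\alpha\beta}=M_{ab}(u)M_{cd}(u')$. Let $w/2\le\re u<w$ and $G=\Rc(2\re u-w)>0$. The Yang-Baxter equation gives $\mathbb M(u^*,u)=G\,\mathbb M(u,u^*)G^{-1}$. In an orthonormal eigenbasis of $G$, with eigenvalues $g_\alpha$, we obtain
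\[
T(u)T(u^*)X=\sum_{\alpha,\beta}\frac{g_\alpha}{g_\beta}\,\mathbb M(u,u^*)_{\alpha\beta}\,X\,\mathbb M(u,u^*)_{\alpha\beta}^* .
\]
So $\mathcal Q(u)=T(u)T(u)^*$ is a completely positive map. Since $\mathcal Q(u)=\mathcal Q(u^*)$, this holds in the whole open strip.

Let $\mathcal Q$ be the integral of $\mathcal Q(u)$ over a small disc in $w/2<\re u<w$. A subspace invariant under all the Kraus operators is invariant under $M_{ab}(u)M_{cd}(w-\bar u)$ for $u$ in the disc. By analyticity in $u$ and $\bar u$ separately, it is invariant under $M_{ab}(0)M_{cd}(0)$. Now
\[
M_{ab}(0)|x_1\dots x_n\rangle=\delta_{ax_n}|b\,x_1\dots x_{n-1}\rangle,
\]
so products of $2n$ such operators give all matrix units. Hence $\mathcal Q$ is irreducible. By the Perron-Frobenius theorem for positive maps \cite{EH}, its spectral radius is a simple eigenvalue with a positive definite eigenvector $\Omega_L$.

Each $T(u)$ commutes with $\mathcal Q$, so $\Omega_L$ is a common eigenvector. The eigenvalue of a positive map on a positive definite eigenvector is its spectral radius. Thus $|\Lambda(u)|^2=\|\mathcal Q(u)\|=\|T(u)\|^2$ in the open strip, and by continuity in the closed strip. Letting $u\downarrow0$ shows that $\Omega_L$ is a ground state.
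\end{proof}

This is the only place where we use that $\rho\ne0$ on $[0,w)$.

\section{The boost and the infinite chain}\label{boost}

\subsection{Boosted translations}

Let $\mathcal D\subset\fA$ consist of the elements whose distance from $\fA_{[-r,r]}$ decays exponentially in $r$. If $|f(j)|\le C(1+|j|)$, the formal sum $h[f]=\sum_jf(j)h_j$ defines the derivation $i[h[f],\cdot\,]$ of $\mathcal D$. By Appendix A it generates a group of automorphisms that preserves $\mathcal D$, and the local operators form a core. For $f=1$ this group is $\tau_t$, with generator $\delta$. For $f(j)=j$ it is the boost $\beta_s$, with generator $\delta_B$. We define
\[
\sigma_\theta=\beta_\theta\,\sigma\,\beta_{-\theta},\qquad S_{m,n}=U_n(\theta)U_{n-1}(\theta)\cdots U_m(\theta).
\]
The next lemma is proved in Appendix B.

\begin{lemma}\label{stair}
Let $A$ be local and $\theta$ real.
\begin{itemize}
\item[(a)] For fixed $m$, $S_{m,n}AS_{m,n}^{-1}$ converges in norm as $n\to\infty$. As $m\to-\infty$ and $n\to\infty$,
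\[
\sigma_\theta(A)=\sigma\big(\lim S_{m,n}AS_{m,n}^{-1}\big),\qquad \sigma_\theta^{-1}(A)=\sigma^{-1}\big(\lim S_{m,n}^{-1}AS_{m,n}\big).
\]
The automorphisms $\sigma_\theta$ commute with each other.
\item[(b)] $\sigma_\theta h_0-h_0=(\sigma-1)q(\theta)$, where $\|q(\theta)\|=\|U'(\theta)\|$ and $q(0)=h_0$.
\item[(c)] $\sigma_\theta(A)$ extends holomorphically to a disc $|\theta|<\theta_0$, with $\theta_0$ independent of $A$. Its derivative at $0$ is $\sigma\delta(A)$.
\end{itemize}
\end{lemma}

Write $\nabla=\sigma-2+\sigma^{-1}$.

\begin{lemma}\label{second}
Put $Q(\theta,\theta')=\beta_{\theta'}\sigma\,q(\theta-\theta')$. Then
\begin{equation}\label{key}
(\sigma_\theta-1)(\sigma_{\theta'}-1)h_0=\nabla Q(\theta,\theta').
\end{equation}
Moreover $\|Q(\theta,\theta')\|=\|U'(\theta-\theta')\|$ and $\beta_sQ(\theta,\theta')=Q(\theta+s,\theta'+s)$.
\end{lemma}

\begin{proof}
The last two statements are immediate. Automorphisms preserving $\mathcal D$ act linearly, by conjugation, on the derivations of $\mathcal D$. We denote a derivation by its formal generator.

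Let $K=\sum_{j>0}jh_j$. The boost has no term on the bond $(0,1)$, so $\beta_s$ commutes with the flow of $K$ and fixes $K$. Also $\nabla K=h_0$ and $(\sigma-1)K=-\sum_{j>0}h_j$. Sum Lemma \ref{stair}(b) over the translates $0<j\le n$. The term at the far end commutes with any fixed observable in the limit $n\to\infty$. Hence
\[
(\sigma_{\theta-\theta'}-1)(\sigma-1)K=\sigma q(\theta-\theta').
\]
Applying $\beta_{\theta'}$ gives $(\sigma_\theta-1)(\sigma_{\theta'}-1)K=Q(\theta,\theta')$. Applying $\nabla$ then gives (\ref{key}) as an identity of derivations. So its two sides differ by a scalar, and the scalar vanishes because both sides have trace zero.
\end{proof}

\subsection{Vacuum states}

The variable $z=e^{v\theta}$ maps the strip $0<\im\theta<w$ onto the upper half-plane. Let $\omega$ be a state invariant under all $\sigma_\theta$. For real $\theta$ define commuting unitaries on its GNS space by
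\[
\hat T(e^{v\theta})A\Omega=\sigma_\theta(A)\Omega,\qquad \hat T(-e^{v\theta})=\hat T(e^{v\theta})^{-1}.
\]
For $\im z>0$ let $\hat T(z)$ be the Poisson integral of these boundary values. We call $\omega$ a \emph{vacuum} if $\hat T(z)$ is holomorphic. The vacua form a compact convex set. If $\omega$ is a vacuum then so is $\omega\circ\beta_s$, with $\hat T(z)$ replaced by $\hat T(e^{vs}z)$.

\begin{prop}\label{vac}
Every limit point of the states $\Omega_L$ is a vacuum.
\end{prop}

\begin{proof}
Label the sites of the ring symmetrically about the origin. By Proposition \ref{dom}, $\hat T_L(\theta)=T(-i\theta)/\Lambda(-i\theta)$ is a holomorphic contraction for $0\le\im\theta\le w$. It satisfies $\hat T_L(\theta+iw)=\hat T_L(\theta)^*$ for real $\theta$.

Fix a real $\theta$ and let $\mathcal M$ be the unitary monodromy matrix built from $PU(\theta)$. It equals a staircase $S_{m,n}$, whose first site is the auxiliary space, followed by a cyclic permutation. So Lemma \ref{stair}(a) gives $\|\mathcal MA-\sigma_\theta(A)\mathcal M\|\to0$ for local $A$, where $\sigma_\theta(A)$ is approximated by operators on the ring. The same is then true of $\tr_0\mathcal M$.

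We claim that $\liminf\|\tr_0\mathcal M\|\ge1$. Let $\mathcal E(X)=N^{-1}\tr_1\big(U(X\otimes1)U^{-1}\big)$, a trace preserving map of $\operatorname{End}V$. The normalized trace of $(\tr_0\mathcal M)(\tr_0\mathcal M)^*$ is the trace of the linear map $\mathcal E^L$. Now $\mathcal E^L(X)$ is the normalized partial trace of $S_{1,L}X_1S_{1,L}^{-1}$ over the sites $1,\dots,L$. By Lemma \ref{stair}(a) it tends to a scalar. So $\mathcal E^L$ tends to a projection of rank one, and the claim follows.

Since $|\Lambda|=\|T\|$, we may divide by the eigenvalue and obtain
\[
\|\hat T_L(\theta)A-\sigma_\theta(A)\hat T_L(\theta)\|\to0 .
\]
Therefore $\langle A'\Omega_L,\hat T_L(\theta)A\Omega_L\rangle\to\omega(A'^*\sigma_\theta A)$ along the subsequence defining $\omega$. The case $A'=1$ shows that $\omega$ is invariant. The left side is a uniformly bounded holomorphic function in the strip. By dominated convergence the Poisson integral of its limiting boundary values is holomorphic.
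\end{proof}

\section{The nature of the excitations}\label{exc}

\subsection{Eigenvalues and dispersion}

Let $\omega$ be a vacuum. By Lemma \ref{stair}(c) it is invariant under $\tau_t$, which is then implemented by $e^{itH}$. The operators $\hat T(z)$ are normal and commute, so we may represent them as multiplication by functions $\lambda(z)$ in a direct integral. We write $\lambda(1)=e^{ip}$ with $-\pi<p\le\pi$, so that $p$ is the momentum.

\begin{prop}\label{spec}
There is $\alpha>0$ such that almost every $\lambda$ is meromorphic on $\mathbb C\setminus\{0\}$, satisfies $\lambda(-z)=1/\lambda(z)$, has modulus one on the real axis, and has
\begin{equation}\label{psi}
\psi(z):=-i\frac{\lambda'(z)}{\lambda(z)}=a+\frac b{z^2}+\sum_k\frac{2\im z_k}{(z-z_k)(z-\bar z_k)},\qquad a,b\ge0,\quad \im z_k\ge\alpha|z_k|>0 .
\end{equation}
The Hamiltonian is multiplication by $E=v\psi(1)$, and $E\ge v|\sin p|$.
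\end{prop}

\begin{proof}
The Taylor coefficients of $\hat T(z)$ at $z=i$ define, almost everywhere, a holomorphic function $\lambda$ on the upper half-plane. It satisfies $|\lambda|\le1$ and $\lambda(-\bar z)=\overline{\lambda(z)}$.

For local $A$ and real $s$ the vector $\hat T(e^{v(s+\theta)})\beta_s(A)\Omega=\beta_s(\sigma_\theta A)\Omega$ extends holomorphically to $|\theta|<\theta_0$. Its Taylor series converges almost everywhere. Taking countably many $A$ and $s$, we see that almost every $\lambda$ continues to the sector $|\arg z|<v\theta_0$, with modulus one on the positive axis. By reflection it has no zeros in that sector. By symmetry the same holds near the negative axis. Thus $\lambda$ is an inner function whose only possible boundary singularities are $0$ and $\infty$, and its canonical factorization gives (\ref{psi}).

By Lemma \ref{stair}(c), $H$ agrees with $v\psi(1)$ on the core of local vectors, so the two are equal. Finally, the Pick kernel $i\big(1-\lambda(z)\overline{\lambda(z')}\big)/(z-\bar z')$ is positive semidefinite. At the two points $\pm1$ its diagonal entries are $\psi(1)$, and its off-diagonal entries have modulus $|\sin p|$.
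\end{proof}

A single zero on the imaginary axis gives exactly $E=v|\sin p|$, the dispersion of des Cloizeaux and Pearson \cite{dCP}. We shall often use that $|x-z_k|$ is comparable to $x+|z_k|$ for $x>0$.

Since $H\ge0$, every vacuum is a ground state. We use two standard facts from \cite{BR}: for a ground state $e^{itH}$ lies in the weak closure of $\fA$, and all translation invariant ground states have the same energy density $e_0$.

Let $\omega'\le C\omega$ be a translation invariant state. It is the vector state of $Y\Omega$, where $Y\ge0$ commutes with $\fA$ and with $\hat T(1)$. This vector has $E=0$ and $p=0$, hence $\lambda\equiv1$ on it, so $\omega'$ is again a vacuum. The extreme vacua are therefore ergodic, and every vacuum is a mixture of them. \emph{From now on $\omega$ is an ergodic vacuum.} Then $\Omega$ is the only translation invariant vector up to a factor, and the spatial averages of any $A\in\fA$ converge strongly to $\omega(A)$. Part (a) of the theorem is proved.

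\subsection{Lorentz invariance}

Let $\mu$ be the spectral measure of $\xi$. We regard it as a measure on functions $\lambda$.

\begin{prop}\label{lor}
One has $\omega(J_0)=0$ and $\omega\circ\beta_s=\omega$.
\end{prop}

\begin{proof}
Each $\omega\circ\beta_s$ is a vacuum, so $\omega(\beta_sh_0)=e_0$. Since $\delta_Bh_0=-J_0-J_1$, it follows that $\omega(\beta_sJ_0)=0$ for all $s$. The finitely supported function $\gamma(x)=\omega([h_x,J_0])$ therefore has $\sum_xx\gamma(x)=0$. By stationarity it also has $\sum_x\gamma(x)=0$.

For real $f$ of finite support put $\hat f(k)=\sum_jf(j)e^{ijk}$. Using $\delta h_j=J_j-J_{j+1}$ we find
\[
2\int|\hat f(p)|^2E\,d\mu=\omega\big([h[f],[H,h[f]]]\big)=-i\sum_{x,y}f(x)\big(f(y)-f(y-1)\big)\gamma(x-y).
\]
The right side is $\int|\hat f(k)|^2g(k)\,dk$ for a trigonometric polynomial $g(k)=O(k^3)$. Only the even part of $g$ contributes, and it is $O(k^4)$. Hence the distribution of $|p|$ under $E\,d\mu$ has density at most $Ck^4$. Together with $E\ge v|\sin p|$ this gives $\mu(0<|p|\le k)\le Ck^4$.

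Take $f_\ell(j)=j\chi(j/\ell)$, with $\chi$ smooth, even, of compact support and equal to one near zero. Then $\hat f_\ell(0)=0$ and $|\hat f_\ell(p)|\le C\ell^2(1+\ell|p|)^{-3}$. So the vectors $h[f_\ell]\Omega$ are bounded. They have no component at $p=0$, and their components on $|p|\ge k$ tend to zero for every $k>0$. They therefore tend weakly to zero. For local $A$ we get $\omega(\delta_BA)=\lim i\,\omega([h[f_\ell],A])=0$.
\end{proof}

The boost is thus implemented by unitaries $e^{isB}$ that fix $\Omega$, and
\begin{equation}\label{cov}
e^{isB}\hat T(z)e^{-isB}=\hat T(e^{vs}z).
\end{equation}
We write $\lambda_s(z)=\lambda(e^{vs}z)$ and $m(\lambda)=|\lambda(1)-1|^4$.

\subsection{The spectral measure of the energy density}

\begin{prop}\label{KL}
The vector $\xi$ is not zero. For $\mu$-almost every point, $\lambda$ is a finite Blaschke product with $\lambda(0)=\lambda(\infty)=1$ and an even number $\mathcal N\ge2$ of zeros. For every measurable $g\ge0$,
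\begin{equation}\label{kl}
\int g\,d\mu=\int d\mu(\lambda)\,\frac{E}{6\pi\mathcal N}\int_{\mathbb R}g(\lambda_\theta)\,m(\lambda_\theta)\,d\theta .
\end{equation}
\end{prop}

\begin{proof}
By Lemma \ref{stair}(a), $\sigma_\theta^{-1}$ maps $\fA_{(-\infty,0]}$ into itself. So the closure of $\fA_{(-\infty,0]}\Omega$ is invariant under $\hat T(z)$ for $z<0$. By analyticity it is also invariant under the shift $\hat T(1)$, and therefore it is all of $\mathcal H$. If $\xi=0$, then $h_1-e_0$ annihilates this subspace and $h$ is a scalar. The boost is then trivial, and (\ref{half}) in Appendix B shows that $\Rc(u)$ is a scalar. This contradicts (H2), since $\Rc(w)$ has rank one.

By Lemma \ref{stair}(b), $\int|\lambda(e^{v\theta})-1|^2d\mu\le4\|U'(\theta)\|^2$. Hence $\int|\lambda(e^{v\theta})-1|^2d\theta<\infty$ almost everywhere. The Poisson formula then shows that $\lambda(z)\to1$ as $z\to0$ or $z\to\infty$ in the sector $\im z\ge\alpha|z|$. So there are finitely many zeros, and $a=b=0$. The phase of $\lambda$ increases by $\pi\mathcal N$ along the positive axis, so $\mathcal N$ is even. By ergodicity $\xi$ has no component with $\lambda\equiv1$.

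Since $Q(\theta,\theta)=\sigma_\theta\beta_\theta h_0$, equation (\ref{key}) with $\theta'=\theta$ gives
\[
|\lambda(1)-1|^2\,e^{i\theta B}\xi=|\lambda(e^{v\theta})-1|^2\,\xi .
\]
Take the expectation of $f(\lambda)g(\lambda_\theta)$ in both sides, for some $f\ge0$. By (\ref{cov}),
\[
\int (fm)(\lambda_{-\theta})\,g(\lambda)\,d\mu=\int f(\lambda)\,(gm)(\lambda_\theta)\,d\mu .
\]
Now choose $f=E/6\pi\mathcal N$ and integrate over $\theta$. Along an orbit $E\,d\theta=dp$, and $p$ goes $\mathcal N/2$ times around the circle. As $\int_0^{2\pi}|e^{ip}-1|^4dp=12\pi$, we have $\int(fm)(\lambda_{-\theta})d\theta=1$. This proves (\ref{kl}).
\end{proof}

Equation (\ref{kl}) is a lattice K\"all\'en-Lehmann representation.

\section{The scaling limit}\label{limit}

\subsection{The energy density at low energy}

Let $\Pi_\epsilon$ be the spectral projection on $\{E/v+|p|\le\epsilon\}$. By (\ref{psi}) there is a constant $C$ with
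\begin{equation}\label{distort}
\Pi_{\epsilon/C}\le e^{isB}\Pi_\epsilon e^{-isB}\le\Pi_{C\epsilon}\qquad\text{for }|s|\le1 .
\end{equation}

The zero $z_k$ contributes at least a constant times $\min(|z_k|,|z_k|^{-1})$ to $\psi(1)$. So on the range of $\Pi_\epsilon$ there are no zeros in an annulus $C\epsilon\le|z|\le1/C\epsilon$. In the annulus with $2C$ in place of $C$, comparison term by term with $\psi(1)$ gives $|\psi(z)|\le C'\epsilon(1+|z|^{-2})$. Integrating from $z=1$, we find $\epsilon_0\in(0,\frac12)$ such that
\[
|\lambda(z)-1|\le\tfrac12\qquad\text{for}\quad\epsilon/\epsilon_0\le|z|\le\epsilon_0/\epsilon .
\]
There $\phi=-i\log\lambda$ is odd and has a Laurent series $\sum_{n\ \rm odd}\phi_nz^n$, with real coefficients $|\phi_n|\le(\epsilon/\epsilon_0)^{|n|}$. We put $P_+=\phi_1$ and $P_-=-\phi_{-1}$. For $\epsilon\le\epsilon_0/2$,
\begin{equation}\label{PE}
p=\sum_n\phi_n=P_+-P_-+O(\epsilon^3),\qquad E/v=\sum_nn\phi_n=P_++P_-+O(\epsilon^3).
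\end{equation}

\begin{lemma}\label{chiral}
For $\epsilon\le\epsilon_0/2$ there are operators $Y_\pm$ on $\Pi_\epsilon\mathcal H$, compatible with compression to smaller $\epsilon$, such that
\[
\|Y_\pm\|\le C\epsilon^2,\qquad \|\Pi_\epsilon\vartheta_\pm\Pi_\epsilon-Y_\pm\|\le\frac{C\epsilon^2}{\log^2\epsilon},\qquad \|[P_\mp,Y_\pm]\|\le\frac{C\epsilon^3}{\log^2\epsilon}.
\]
Let $|s|\le1$, let $\epsilon$ be small, and let $\Pi\le\Pi_\epsilon$ be a spectral projection. Put $\Pi^s=e^{isB}\Pi e^{-isB}$. Then conjugation by $e^{isB}$ sends $\Pi P_\pm$ to $e^{\pm vs}\Pi^sP_\pm$, and $\Pi Y_\pm\Pi$ to $e^{\pm2vs}\Pi^sY_\pm\Pi^s$.
\end{lemma}

\begin{proof}
Let $f_k$ be the finitely supported function whose second difference is $\delta_{j0}-(2k+1)^{-1}1_{|j|\le k}$. Put $\Phi_k=h[f_k]$. By ergodicity and $\omega(J_0)=0$ we have the strong limits
\begin{equation}\label{hJ}
\nabla\Phi_k\to h_0-e_0,\qquad(\sigma^{-1}-1)\,\delta\Phi_k\to J_0 .
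\end{equation}
Consider $D_k(z,z')=[\hat T(z),[\hat T(z'),\Phi_k]]$. For $z=e^{v\theta}$ and $z'=e^{v\theta'}$ positive, Lemma \ref{second} gives
\[
D_k(z,z')=\Big(Q-\frac1{2k+1}\sum_{|j|\le k}\sigma^jQ\Big)\hat T(z)\hat T(z'),\qquad Q=Q(\theta,\theta').
\]
This has norm at most $2\|U'(\theta-\theta')\|$ and converges strongly to $(Q-\omega(Q))\hat T(z)\hat T(z')$. Changing the sign of $z$ or $z'$ only multiplies $D_k$ by unitaries on both sides. For complex arguments $D_k$ is the Poisson integral of these values in each variable. The harmonic measure from $z$ of the set $\{x:|\log|x/z||>r\}$ is $O(e^{-r})$. So (\ref{decay}) gives, in the closed upper half-plane without the origin,
\begin{equation}\label{Dbound}
\|D_k(z,z')\|\le C\big(1+\big|\log|z/z'|\big|\big)^{-2}.
\end{equation}
The strong limit $D(z,z')$ exists there. By Lemma \ref{second} and Proposition \ref{lor} it satisfies $e^{isB}D(z,z')e^{-isB}=D(e^{vs}z,e^{vs}z')$.

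Now restrict to $\Pi_\epsilon\mathcal H$ and put $X_k=\Pi_\epsilon\Phi_k\Pi_\epsilon$. For $z,z'$ in the upper half of the annulus, expand $\phi=-i\log\hat T$ in powers of $\hat T-1$, which has norm at most $\frac12$. This expresses $[\phi(z),[\phi(z'),X_k]]$ as a norm convergent series of left and right multiples of $\Pi_\epsilon D_k(z,z')\Pi_\epsilon$. Its norm is at most $4\|D_k(z,z')\|$. Since $\phi$ is odd, the bound (\ref{Dbound}) and the strong convergence extend to the whole annulus.

Apply Cauchy's formula on the outer circle for a positive index and on the inner circle for a negative one. The strong limits $Y_{nm}=-\lim_k[\phi_n,[\phi_m,X_k]]$ exist and satisfy
\begin{equation}\label{Ynm}
\|Y_{nm}\|\le C(\epsilon/\epsilon_0)^{|n|+|m|}\times\begin{cases}1,&nm>0,\\ \log^{-2}\epsilon,&nm<0.\end{cases}
\end{equation}
The same bounds hold before the limit, uniformly in $k$. Set $Y_+=Y_{11}$ and $Y_-=Y_{-1,-1}$.

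On this subspace $\sigma=e^{i\ad p}$, $\delta=i\ad E$ and $\|\ad p\|\le2\epsilon$. So (\ref{hJ}) and (\ref{PE}) give
\[
\Pi_\epsilon(h_0-e_0)\Pi_\epsilon=G_1(\ad p)\sum_{n,m}Y_{nm},\qquad
\Pi_\epsilon J_0\Pi_\epsilon=-v\,G_2(\ad p)\sum_{n,m}m\,Y_{nm}.
\]
Here $G_1(x)=(2-2\cos x)/x^2$ and $G_2(x)=i(e^{-ix}-1)/x$ are both $1+O(x)$. By (\ref{Ynm}) the two operators equal $Y_++Y_-$ and $-v(Y_+-Y_-)$, up to $O(\epsilon^2/\log^2\epsilon)$. This proves the first two estimates. The third follows from $[\phi_{-1},Y_{11}]=[\phi_1,Y_{1,-1}]$ and its mirror image.

The last statement follows from (\ref{cov}) and the covariance of $D$. Indeed, the Laurent coefficients can be computed on the circle $|z|=1$ or on the circle $|z|=e^{vs}$.
\end{proof}

Since $\vartheta_\pm$ is bounded, we conclude that
\begin{equation}\label{dim2}
\|\Pi_\epsilon\vartheta_\pm\Pi_\epsilon\|\le C\epsilon^2\qquad\text{for all }\epsilon>0 .
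\end{equation}

Fix $M$ and a Schwartz function $F$, and let $\Pi\le\Pi_{M/\ell}$ be a spectral projection. Put $j=\ell x$ and $vt=\ell y$ in (\ref{Theta}). By (\ref{PE}), the translation by $(j,t)$ is implemented on $\Pi\mathcal H$ by $\exp i\ell\big((y+x)P_++(y-x)P_-\big)$, up to $O((|x|+|y|)\ell^{-2})$. By Lemma \ref{chiral} we may replace $\vartheta_\pm$ by $Y_\pm$ and drop $P_\mp$ from the exponent. The sum over $j$ is then the Riemann sum of a Lipschitz function. Altogether
\begin{equation}\label{approx}
\Pi\Theta^\pm_\ell(F)\Pi=\Pi\,\mathsf Y^\pm_\ell(F^\pm)\,\Pi+O(\log^{-2}\ell),\qquad
\mathsf Y_\ell^\pm(f)=\frac{\ell^2}v\int f(y)\,e^{i\ell yP_\pm}Y_\pm e^{-i\ell yP_\pm}dy .
\end{equation}

\subsection{The limiting fields}

Call $F$ \emph{band limited} if its Fourier transform $\hat F(k,k')=\int F\,e^{i(kx+k'y)}dx\,dy$ has compact support. If the support lies in $|k|+|k'|\le M$, then $\Theta^\pm_\ell(F)$ changes $E/v+|p|$ by at most $M/\ell$. So for band limited functions whose radii add up to $M$, (\ref{dim2}) gives
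\[
\|\Theta^{s_1}_\ell(F_1)\cdots\Theta^{s_n}_\ell(F_n)\Omega\|\le\prod_iCM^2\sup_{x,y}\,(1+|x|+|y|)^3|F_i(x,y)| .
\]
Decomposing general test functions dyadically in frequency, we see that these vectors are bounded by Schwartz seminorms, uniformly in $\ell$.

Every sequence $\ell\to\infty$ therefore has a subsequence along which all correlation functions converge to tempered distributions. Fix such a subsequence. The Wightman reconstruction gives Hermitian fields $\Theta^\pm(F)$ that are covariant under translations, with positive energy. We shall identify them completely, and this will prove convergence of the full family. Band limited functions are dense, so it suffices to use them when convenient.

\medskip\noindent\emph{Chirality.} By (\ref{approx}), $\Theta^\pm(F)$ depends only on $F^\pm$. We write it as $\mathsf T_\pm(F^\pm)$.

\medskip\noindent\emph{Locality.} Let $v_0$ be the Lieb-Robinson velocity of Appendix A. Suppose that $F$ and $G$ have compact supports on which $v|x-x'|>v_0|y-y'|$. Then the commutators of their lattice fields tend to zero in norm.

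If $f$ and $g$ have disjoint compact supports, write $f=F^\pm$ and $g=G^\pm$ with $F,G$ supported near $y=0$. This gives $[\mathsf T_\pm(f),\mathsf T_\pm(g)]=0$. For arbitrary compactly supported $f$ and $g$, write $f=F^+$ and $g=G^-$ with $F,G$ supported near a large time $y_0$. Their supports then lie near $x=-y_0$ and $x=y_0$. This gives $[\mathsf T_+(f),\mathsf T_-(g)]=0$.

\medskip\noindent\emph{The generator.} Let $G$ have compact support. Take $F=\chi(x)g(y)$, where $\chi$ and $g$ have compact support, $\int g=1$, and $\chi=1$ on a long interval. We have $\vartheta_++\vartheta_-=h_0-e_0$, and $\sum_jh_j$ generates $\tau_t$. So the Lieb-Robinson bound gives
\[
[\Theta_\ell^+(F)+\Theta_\ell^-(F),\Theta_\ell^\pm(G)]=i\Theta^\pm_\ell(\partial_yG)+o(1).
\]
Together with locality this yields
\begin{equation}\label{gen}
[\mathsf T_\pm(\chi),\mathsf T_\pm(f)]=i\mathsf T_\pm(f')\qquad\text{whenever $\chi=1$ near the support of $f$.}
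\end{equation}

\medskip\noindent\emph{Dilations.} We treat $\mathsf T_+$. The field $\mathsf T_-$ is handled in the same way, with the opposite boost. Let $\Psi_\ell=\Theta^+_\ell(F_1)\cdots\Theta^+_\ell(F_n)\Omega$ with band limited $F_i$, and let $M$ be the sum of their radii. Let $\Pi$ be any spectral projection between $\Pi_{M/\ell}$ and $\Pi_{M'/\ell}$, for a fixed $M'$. Inserting $\Pi$ between the factors does not change $\Psi_\ell$. So by (\ref{approx}),
\begin{equation}\label{Psi}
\Psi_\ell=\Pi\,\mathsf Y^+_\ell(F_1^+)\,\Pi\cdots\Pi\,\mathsf Y^+_\ell(F_n^+)\,\Omega+O(\log^{-2}\ell).
\end{equation}
By Lemma \ref{chiral}, the boost $e^{isB}$ with $|s|\le1$ turns the main term into the same expression for $e^{vs}\ell$ and $\Pi^s$. By (\ref{distort}) we can choose $\Pi$ and $M'$ so that $\Pi^s$ is admissible too. Hence
\[
\|e^{isB}\Psi_\ell-\Psi_{e^{vs}\ell}\|\le C\log^{-2}\ell\qquad(|s|\le1).
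\]
These errors are summable along $\ell=e^{vr}$, $r=1,2,\dots$. Therefore
\begin{equation}\label{strong}
e^{-i(\log\ell)B/v}\,\Psi_\ell\ \longrightarrow\ \Psi\in\mathcal H\qquad\text{in norm as }\ell\to\infty .
\end{equation}
In particular the correlation functions of $\Theta^+_\ell$ converge without passing to a subsequence. Replacing $f$ by $af(\cdot/a)$ in $\mathsf Y^+_\ell(f)$ is the same as replacing $\ell$ by $a\ell$. By (\ref{Psi}) the limits are invariant under this substitution. So $\mathsf T_+$ has scaling dimension two.

\medskip\noindent\emph{Uniqueness of the vacuum.} The spectral measure of $\ell H/v$ in $\Psi_\ell$ converges weakly to that of the translation generator in the corresponding vector of the limit theory. For large $\ell$, the component of $\Psi_\ell$ with $E=0$ has $\lambda\equiv1$, so it is $\langle\Omega,\Psi_\ell\rangle\Omega$.

The boost in (\ref{strong}) transforms $\ell E/v$ into $\psi(1/\ell)$. By (\ref{psi}), $\psi(1/\ell)\ge\psi(1)/C$ for $\ell\ge1$. So the weight of $\Psi_\ell$ on $\{0<\ell E/v\le\eta\}$ is at most the weight of $\Psi$ on $\{0<\psi(1)\le C\eta\}$, up to $o(1)$. The latter tends to zero with $\eta$. Hence, in the space generated by $\mathsf T_+$, the only translation invariant vectors are the multiples of the vacuum.

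\subsection{The Virasoro algebra and its central charge}

We use the following form of the L\"uscher-Mack theorem \cite{LM}. \emph{Let $\mathsf T$ be a local, Hermitian, tempered Wightman field on the line, with positive energy and a unique vacuum. Suppose that it has scaling dimension two and satisfies (\ref{gen}). Then it satisfies (\ref{Vir}) for a constant $c\ge0$.}

We have checked these hypotheses. So $\mathsf T_\pm$ are stress tensors, with central charges $c_\pm$.

Let $A_\pm$ be polynomials in $\mathsf T_\pm$. The translations along the direction $x=y$ fix $A_-$ and translate $A_+$. Averaging over them gives $\langle A_+A_-\rangle=\langle A_+\rangle\langle A_-\rangle$. As the two fields commute, all correlation functions are determined by $c_+$ and $c_-$.

It remains to compute these two numbers. For band limited $F$ and large $\ell$, Poisson summation gives
\[
\big\|(\Theta^+_\ell(F)+\Theta^-_\ell(F))\Omega\big\|^2=\frac{\ell^4}{v^2}\int|\hat F(\ell p,\ell E/v)|^2d\mu .
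\]
Insert (\ref{kl}), and use $p$ as the variable along each orbit, so that $d\theta=dp/E$. For a fixed finite Blaschke product only the two ends $z\to0$ and $z\to\infty$ of the orbit contribute as $\ell\to\infty$. There $p\to0$ with opposite signs, and $E/v|p|\to1$. So $\ell^4$ times the orbit integral tends to
\[
\frac1v\int_0^\infty\big(|\hat F(k,k)|^2+|\hat F(-k,k)|^2\big)k^3dk .
\]
Since $E\ge v|\sin p|$, this quantity is bounded by $C\mathcal N$ before the limit. As $\int E\,d\mu<\infty$, dominated convergence applies. Comparison with (\ref{two}) gives
\[
c_+=c_-=\frac{48\pi^2}{v^3}\int\frac{E}{6\pi\mathcal N}\,d\mu ,
\]
which is (\ref{cformula}).

This number does not depend on the subsequence, so the whole family converges. It is positive by Proposition \ref{KL}. By the unitarity theorem of Friedan, Qiu and Shenker \cite{FQS}, a positive central charge is either at least $1$ or of the form $1-6/m(m+1)$ with an integer $m\ge3$. Hence $c\ge1/2$, and the theorem is proved. \qed

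\medskip
As a check, take the six-vertex model at $w=\pi/2$, which is the $XX$ chain. Then $v=2$, the vector $\xi$ consists of one particle and one hole, so that $\mathcal N=2$, and $\langle\xi,H\xi\rangle=2/\pi$. Equation (\ref{cformula}) gives $c=1$.

\section{Conclusion}\label{concl}

We have shown that, for the solutions satisfying (H1)--(H4), the link observed in \cite{PM} between the curve of the weights and massless excitations holds for any number of states and extends to conformal invariance of the energy density. The form of the curve enters through the decay (\ref{decay}). This decay removes the trace of the stress tensor and makes the errors summable over all length scales.

Some questions remain open. We have not evaluated (\ref{cformula}) for interacting models, where the values $c=3s/(s+1)$ are expected for the fused chains. We have not constructed the other primary fields, and we have not proved that the vacuum is unique. The condition $\rho\neq0$ on $[0,w)$ excludes regimes with bound states, but it was needed only for Proposition \ref{dom}. The theorem therefore extends to any model satisfying the other hypotheses for which one eigenvalue dominates throughout the physical strip. Branch 1B of \cite{PM} lacks the crossing symmetry (H2), and branches 2A and 2B are not Hermitian in their massless regime. They will require further ideas.

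\section*{Appendix A: Linearly growing interactions}
\setcounter{equation}{0}\renewcommand{\theequation}{A.\arabic{equation}}

General results on such interactions can be found in \cite{TWW}. We need only the following version of the Lieb-Robinson argument \cite{LR}.

Let $|f(j)|\le C_0(1+|j|)$, and let $\alpha_t$ be the evolution generated by $h[f]$ truncated to a finite interval. For $A\in\fA_{[-m,m]}$ let $G_r(t)$ be the supremum of $\|[\alpha_tA,Y]\|$ over $Y\in\fA_{[r,\infty)}$ with $\|Y\|\le1$. For $r>m$, compare $\alpha_t$ with the evolution from which the bond $(r-1,r)$ is removed. Duhamel's formula gives
\[
G_r(t)\le2\|h\|\,|f(r-1)|\,\Big|\int_0^tG_{r-1}(s)\,ds\Big| .
\]
Iterating from $G_m\le2\|A\|$, we obtain
\[
G_r(t)\le2\|A\|\frac{(2\|h\||t|)^{r-m}}{(r-m)!}\prod_{j=m}^{r-1}|f(j)|\le2\|A\|\binom rm\big(2C_0\|h\||t|\big)^{r-m}.
\]
The same holds on the left. For $f=1$ the first inequality gives a light cone with velocity $v_0=6\|h\|$.

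In general the bound is at most $2\|A\|2^{-r/2}$ when $r\ge2m$ and $|t|\le(16C_0\|h\|)^{-1}$. So for these times the truncated evolutions converge, and the limit preserves $\mathcal D$. The group law extends both facts to all times. The exponential bounds allow us to differentiate term by term on $\mathcal D$. Being dense and invariant, $\mathcal D$ is a core for the generator. Its elements are limits of local operators in the graph norm, so the local operators form a core as well.

\section*{Appendix B: The staircase relations}
\setcounter{equation}{0}\renewcommand{\theequation}{B.\arabic{equation}}

Here we prove Lemma \ref{stair}. We have $U'(0)=ih$. Put $g=-iU^{-1}U'$. Differentiating the Yang-Baxter equation at zero in one of its arguments gives the Sutherland relation
\[
(U_2U_1)^{-1}h_1(U_2U_1)=h_2+g_1-U_1^{-1}g_2U_1 .
\]
Let $S=S_{m,n}$ and $q_j=S_{m,j-1}^{-1}g_jS_{m,j-1}$, with $S_{m,m-1}=1$. Then
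\begin{equation}\label{suth}
-iS^{-1}S'=\sum_{j=m}^nq_j,\qquad S^{-1}h_jS=h_{j+1}+q_j-q_{j+1}\quad(m\le j<n).
\end{equation}
Multiplying the second relation by $j-m+1$ and summing, we get
\[
\sum_{j=m}^nq_j=S^{-1}\sum_{j=m}^{n-1}(j-m+1)h_j\,S-\sum_{j=m}^n(j-m)h_j+(n-m+1)q_n .
\]

For local $A$, the operator $\gamma_\theta(A)=S^{-1}AS$ is independent of $n$ once $n$ is large. It then commutes with $q_n=S^{-1}U_ng_nU_n^{-1}S$. Let $K_m=\sum_{j>m}(j-m)h_j$, with flow $\kappa^m_\theta$. The last identity gives
\[
\partial_\theta\gamma_\theta(A)=i[K_m,\gamma_\theta(A)]-\gamma_\theta\big(i[K_{m-1},A]\big).
\]
This extends to $\mathcal D$, because $\gamma_\theta$ maps $\fA_{[-r,r]}$ into $\fA_{[-r,r+1]}$ for $r\ge|m|$. So $\kappa^m_{-\theta}\gamma_\theta\kappa^{m-1}_\theta$ is constant in $\theta$, and $\gamma_\theta=\kappa^m_\theta\kappa^{m-1}_{-\theta}$ is an automorphism.

If automorphisms converge pointwise to an automorphism, then so do their inverses. This gives the first formula in
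\begin{equation}\label{half}
\lim_{n\to\infty}\Ad S_{m,n}=\kappa^{m-1}_\theta\kappa^m_{-\theta},\qquad
\lim_{m\to-\infty}\Ad S_{m,n}=\bar\kappa^n_{-\theta}\bar\kappa^{n+1}_\theta ,
\end{equation}
where $\bar\kappa^n$ is the flow of $\sum_{j<n}(n-j)h_j$. The second formula follows by applying the result for $\gamma$ to the mirror solution $PUP$ at $-\theta$, since $U(-\theta)=U(\theta)^{-1}$.

The flow $\kappa^m$ acts on the sites greater than $m$, and $\bar\kappa^m$ on the remaining ones. Also $\beta_\theta=\kappa^0_\theta\bar\kappa^0_{-\theta}$. Writing $S_{m,n}=S_{1,n}S_{m,0}$, we find
\[
\lim\Ad S_{m,n}=\kappa^0_\theta\bar\kappa^0_{-\theta}\,\kappa^1_{-\theta}\bar\kappa^1_\theta=\beta_\theta\,\sigma\beta_{-\theta}\sigma^{-1}=\sigma_\theta\sigma^{-1}.
\]
The left side commutes with $\sigma$, so $\sigma_\theta$ does. Conjugating by the boost shows that all the $\sigma_\theta$ commute. This proves (a).

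By (\ref{half}), $q_0$ has a limit $\tilde q$ as $m\to-\infty$, of norm $\|g\|=\|U'\|$. Equation (\ref{suth}) becomes $\sigma\sigma_\theta^{-1}h_0=h_1+(1-\sigma)\tilde q$. This is (b), with $q(\theta)=\sigma_\theta\sigma^{-1}\tilde q$.

For (c), choose $\theta_0$ so that $\|\Ad\Rc_j(-i\theta)-1\|\le\frac12$ for complex $|\theta|<\theta_0$. Take $m$ to the left of the support of $A$ and put $A_n=S_{m,n}AS_{m,n}^{-1}$. For $n$ beyond the support, $A_{n-1}$ commutes with $\Rc_{n+1}$. Hence
\[
A_{n+1}-A_n=\big(\Ad\Rc_{n+1}(-i\theta)-1\big)(A_n-A_{n-1}).
\]
So $A_n$ converges uniformly in the disc. The derivative of the limit at $\theta=0$ is $\delta(A)$.

\end{document}
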